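\documentclass[12pt,twoside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Mat}{{\rm Mat}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Qop}{\mathcal{Q}}
\newcommand{\Test}{\mathcal{T}}
\newcommand{\Good}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
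\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Smoothness without uniform hyperbolicity]{Smoothness of Lyapunov exponents for random cocycles without uniform hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The top Lyapunov exponent of a random product of finitely many matrices is analytic under projective uniform hyperbolicity, but elsewhere it may be no better than H\"older. Avila, Eskin and Viana asked whether it is of class $C^k$ on some open set of pairs in $\SL_2(\R)$ that are not uniformly hyperbolic. We prove that it is for $k=1$, and that in every dimension $m\geq 3$ the answer is positive for every finite $k$. No arithmetic condition is imposed on the matrices. The last section treats Schr\"odinger cocycles with weak discrete disorder.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

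Matrices $A_1,\dots,A_\kappa\in\SL_m(\R)$ and positive weights $p_1,\dots,p_\kappa$ of sum one determine a \emph{random cocycle}
\[
F(\omega,v)=(\sigma\omega,A_{\omega_0}v),\qquad (\omega,v)\in\{1,\dots,\kappa\}^\N\times\R^m ,
\]
over the Bernoulli shift $\sigma$. Its \emph{top Lyapunov exponent} is the almost sure limit
\[
L_1(A,p):=\lim_{n\to\infty}\frac1n\log\norm{A_{\omega_{n-1}}\cdots A_{\omega_0}} .
\]
This paper is about the differentiability of $L_1$ as a function of the matrices.

\bigskip

Ruelle~\cite{Ru} showed that $L_1$ is analytic near projectively uniformly hyperbolic cocycles. Outside this class, the general theory gives moduli of continuity. Continuity itself is due to Bocker-Neto and Viana~\cite{BV} for $m=2$, and to Avila, Eskin and Viana~\cite{AEV} for all $m$. Le Page~\cite{LP} obtained H\"older continuity from irreducibility and a simple top exponent, and Duarte and Graxinha~\cite{DG} extended this to non-invertible and non-compact cocycles. Pointwise H\"older estimates without irreducibility were found by Tall and Viana~\cite{TV} for $m=2$, and recently in higher dimensions by Barrientos~\cite{Ba} and Barreto et al.~\cite{BSTV}. The H\"older exponent can be arbitrarily small, by Halperin's example~\cite{ST} and the bounds of Bezerra and Duarte~\cite{BeDu}. The dependence on the weights alone is much better, see Peres~\cite{Pe}.

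These obstructions leave room for smoothness when the gap between the first two exponents is small compared with the entropy. Avila, Eskin and Viana~\cite[Section~1]{AEV} single out the following problem as having resisted all available techniques.
\begin{quote}
\emph{Fix $1\leq k<\infty$ and consider pairs in $\SL_2(\R)$ with equal weights. Is $L_1$ of class $C^k$ on some non-empty open set of pairs that are not uniformly hyperbolic?}
\end{quote}
The closest results concern stationary measures. Bourgain~\cite{Bo1,Bo3} and Boutonnet, Ioana and Salehi Golsefidy~\cite{BISG} obtained smooth densities from expansion in $\SL_2(\R)$; see also Benoist and Quint~\cite{BQ}. Kittle~\cite{Ki} obtained absolute continuity by entropy methods. The theorems of~\cite{Bo1,Bo3,BISG,Ki} require algebraic entries or exponential separation of the products, and so they do not apply on open sets.

\bigskip

We answer the question for $k=1$. The exponent is $C^1$ on a full neighborhood of every tuple of rotations that are not all of order dividing four (Theorem~\ref{thm dim 2}). In every dimension $m\geq3$ we answer the corresponding question for all $k$, again with two matrices (Theorem~\ref{thm dim m}). The case $m=2$, $k\geq2$ is not settled here.

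\bigskip

The two proofs are independent. For $m\geq3$ we build cocycles that are almost conformal on a dominating plane. The random motion of this plane scatters high frequencies at a definite rate, while the projective action inside the plane expands as slowly as we wish. The Markov operator is therefore quasi-compact on as many Sobolev spaces as we need. This is the transversality mechanism of Tsujii~\cite{Ts} and Faure~\cite{Fa}, which Zhang~\cite{Zh} used to study the smooth dependence of SRB measures. The perturbation argument with loss of derivatives is in the spirit of Gou\"ezel and Liverani~\cite{GL}.

For $m=2$ there is no transverse direction. An exact formula reduces the theorem to showing that the stationary measures have densities which vary continuously in $L^2$. As in Varj\'u~\cite{Va} and Kittle~\cite{Ki}, we estimate the measure one scale at a time, using distinct products that lie close together as a source of smoothing. Breuillard's strong Tits alternative~\cite{Br} provides such products for all parameters, but at unknown and possibly super-exponentially small distances. The main new step (Proposition~\ref{smoothing}) shows that a single cluster of products removes a whole band of frequencies, even if it carries little entropy. This step needs an $L^2$ bound at coarser scales, which a reverse H\"older inequality supplies inductively.

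\bigskip

Section~\ref{statements} contains the statements, and Section~\ref{Markov} treats $m\geq3$. Sections~\ref{coarse} to~\ref{densities} construct the densities for $m=2$, and Section~\ref{diff} deduces differentiability. Section~\ref{Schro} concerns Schr\"odinger cocycles.

\section{Statement of results}\label{statements}

Let $\Delta_\kappa$ be the open simplex of positive probability vectors, with $\kappa\geq 2$. To a parameter $a=(A,p)\in\SL_m(\R)^\kappa\times\Delta_\kappa$ we attach the measure $\mu=\sum_i p_i\delta_{A_i}$. A probability $\eta$ on $\Pp(\R^m)$ is $\mu$-\emph{stationary} if $\eta=\int g_\ast\eta\,d\mu(g)$.

\begin{definition}
The tuple $A$ is \emph{projectively uniformly hyperbolic} if the ratio of the first two singular values of $A_{i_n}\cdots A_{i_1}$ grows exponentially in $n$, uniformly in the word. For $m=2$ this is uniform hyperbolicity.
\end{definition}

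This property fails as soon as some $A_i$ has a non-real eigenvalue of maximal modulus.

\begin{theorem}\label{thm dim 2}
Let $R\in\SO(2)^\kappa$ satisfy $R_i^4\neq I$ for some $i$, and let $p^0\in\Delta_\kappa$. Then $(R,p^0)$ has a neighborhood in $\SL_2(\R)^\kappa\times\Delta_\kappa$ on which
\begin{enumerate}
\item no cocycle is uniformly hyperbolic;
\item $L_1>0$, unless $A$ lies in a conjugate of $\SO(2)$;
\item $L_1$ is of class $C^1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm dim m}
Given $m\geq3$ and $1\leq k<\infty$, there is $A^\ast\in\SL_m(\R)^2$ such that, on a neighborhood of $(A^\ast,(\frac12,\frac12))$ in $\SL_m(\R)^2\times\Delta_2$,
\begin{enumerate}
\item no cocycle is projectively uniformly hyperbolic;
\item $L_1$ is of class $C^k$.
\end{enumerate}
\end{theorem}

\begin{remark}
The cocycles constructed for Theorem~\ref{thm dim m} have a dominated splitting with a two-dimensional dominating bundle. Ruelle's theorem thus applies to the sum $L_1+L_2$ of the first two exponents, but not to $L_1$.
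\end{remark}

For $m=2$ and $a$ near $(R,p^0)$, let $\eta_a^+$ and $\eta_a^-$ be the stationary measures of $\sum p_i\delta_{A_i}$ and $\sum p_i\delta_{A_i^{-1}}$. By Lemma~\ref{separation} they are unique unless $A$ lies in a conjugate of $\SO(2)$. In that case we take both to be the invariant probability of that conjugate.

\begin{theorem}\label{thm densities}
Given $(R,p^0)$ as in Theorem~\ref{thm dim 2} and $2\leq q<\infty$, there is a neighborhood of $(R,p^0)$ on which the measures $\eta_a^\pm$ have densities $\rho_a^\pm\in L^q$, and the maps $a\mapsto\rho_a^\pm\in L^q$ are continuous.
\end{theorem}

\section{The Markov operator in dimension three and higher}\label{Markov}

\subsection{A bound at high frequencies}
Let $X$ be a compact Riemannian manifold with non-negative Laplacian $\Delta$. Put $\Lambda=(1+\Delta)^{1/2}$, and let $\norm{f}_s=\norm{\Lambda^sf}_{L^2}$ be the norm of the Sobolev space $H^s$. A diffeomorphism $g$ acts on covectors by $\hat g(x,\xi)=(gx,Dg(x)^{-T}\xi)$. We write $J_g$ for its Jacobian.

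We use the calculus of classical pseudo-differential operators~\cite[Section~18.1]{Ho}. Conjugation by a diffeomorphism preserves this class and transports principal symbols by $\hat g$. An operator $B$ of order $0$, possibly matrix valued, whose principal symbol has norm $<c$ everywhere, satisfies
\begin{equation}\label{garding}
\norm{Bf}_0\leq c\,\norm{f}_0+C\,\norm{f}_{-1/2}.
\end{equation}
The constants are locally uniform in smooth families.

\begin{lemma}\label{schur}
Let $\mathcal{L}f=\sum_w b_w\cdot f\circ g_w$ be a finite sum, where the $g_w$ are diffeomorphisms and the $b_w\geq0$ are smooth. On non-zero covectors put
\[
\sigma_w(x,\xi):=b_w(x)\,J_{g_w}(x)^{-1/2}\left(\frac{|\xi|}{|\hat g_w(x,\xi)|}\right)^{s},
\]
\[
\Sigma_1:=\sup\sum_w\sigma_w,\qquad \Sigma_2:=\sup\sum_w\sigma_w\circ\hat g_w^{-1}.
\]
If $\Sigma_1\Sigma_2<\frac14$, then $\norm{\mathcal{L}f}_s\leq\frac12\norm{f}_s+C\norm{f}_{s-1/2}$, with $C$ locally uniform in smooth families.
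\end{lemma}

\begin{proof}
The operator $U_wf=J_{g_w}^{1/2}f\circ g_w$ is unitary on $L^2$. We have $\Lambda^s\mathcal{L}\Lambda^{-s}=\sum_wB_wU_w$, where $B_w$ has order $0$ and principal symbol $\sigma_w$. Fix a small $t>0$. Take $E_w$ and $F_w$ of order $0$ with principal symbols $(\sigma_w+t)^{1/2}$ and $\sigma_w(\sigma_w+t)^{-1/2}$. Then $B_w-E_wF_w$ has order $-1$.

The principal symbol of the row $(E_w)_w$ has squared norm at most $\Sigma_1+O(t)$. Moreover
\[
\sum_w\norm{F_wU_wf}_0^2=\Big\langle\sum_wU_w^\ast F_w^\ast F_wU_wf,\,f\Big\rangle ,
\]
and the operator on the right is pseudo-differential with principal symbol in $[0,\Sigma_2]$. Apply~\eqref{garding} to both operators.
\end{proof}

\subsection{The model}
Fix $m\geq3$ and $k$. In this section implicit constants depend only on $m$ and $k$ until $n$ and $\delta$ have been chosen. Put $r=2^{-1/2}$ and $\varrho=r^{1/m}$. Write vectors of $\R^m$ as $(z,h)$, with $z\in\C$ and $h=(h_1,h_2)\in\R\times\R^{m-3}$. For small $\delta>0$ and $j\in\{0,1\}$, let $A_j^\delta\in\SL_m(\R)$ be the positive multiple of the real linear map
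\[
(z,h_1,h_2)\mapsto(\,iz+\delta jh_1,\;\; rh_1+j\operatorname{Re}z,\;\;\varrho h_2\,).
\]
The leading eigenvalues of $A_0^\delta$ are not real, and this persists under perturbation.

On the part of $X=\Pp(\R^m)$ where $z\neq0$ we use the coordinates $(\theta,h)\mapsto[e^{i\theta}:h]$, with $(\theta,h)\sim(\theta+\pi,-h)$. For bounded $h$, the map $A^\delta_j$ reads
\begin{equation}\label{model}
\begin{gathered}
\theta'=\theta+\tfrac\pi2-\delta jh_1\cos\theta+O(\delta^2),\\
h_1'=rh_1+j\cos\theta+O(\delta),\qquad h_2'=\varrho h_2+O(\delta),
\end{gathered}
\end{equation}
with errors measured in $C^1$. Choose $H$ with $\varrho(H+1)+2\leq H$. Both maps send $K_1=\{|h|\leq H+1\}$ into the interior of $K_0=\{|h|\leq H\}$, and so do all nearby maps. Fix a smooth function $0\leq\chi\leq1$, supported in $K_1$ and equal to $1$ on $K_0$. For $a=(A,p)$ near $(A^\delta,(\frac12,\frac12))$ define
\[
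\Qop_af:=\chi\sum_jp_j\,f\circ A_j,\qquad\text{so that}\qquad \Qop_a^nf=\chi\sum_{|w|=n}p_w\,f\circ A_w .
\]
Here $A_w$ and $p_w$ are the products along the word $w$. We give $X$ a metric which equals $d\theta^2+\delta^2|dh|^2$ on $K_1$.

\begin{proposition}\label{LY}
There are $n$, $\delta$, $C$ and a neighborhood $\mathcal U$ of $(A^\delta,(\frac12,\frac12))$ such that, for all $a\in\mathcal U$ and $s\in\{m,\dots,m+k+1\}$,
\[
\norm{\Qop_a^nf}_s\leq\tfrac12\norm{f}_s+C\norm{f}_{s-1/2}.
\]
\end{proposition}

\begin{proof}
We bound the quantities $\Sigma_1,\Sigma_2$ of the operator $\Qop^n_a$ at the model, for fixed $n$, in the limit $\delta\to0$.

Write covectors as $\xi=\tau\,d\theta+\delta\,\zeta\cdot dh$, so that $|\xi|^2=\tau^2+|\zeta|^2$. By~\eqref{model}, the relation between $\xi$ and its image $\xi'$ converges, uniformly on $K_1$, to
\[
\tau=\tau',\qquad\zeta_1=r\zeta_1'-j\tau'\cos\theta,\qquad\zeta_2=\varrho\zeta_2' .
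\]
Apply the limit maps with independent fair digits $j_0,\dots,j_{n-1}$, and put $\theta_l=\theta+l\pi/2$. The Jacobian is the constant $J=(r\varrho^{m-3})^n$. The final point and covector satisfy
\begin{gather*}
h_1^{(n)}=r^nh_1+Y,\qquad Y=\sum_lr^{n-1-l}j_l\cos\theta_l,\\
|\xi^{(n)}|^2=\tau^2+r^{-2n}(\zeta_1+\tau Z)^2+\varrho^{-2n}|\zeta_2|^2,\qquad Z=\sum_lr^lj_l\cos\theta_l .
\end{gather*}

For one parity of $l$, the number $|\cos\theta_l|$ is constant and at least $2^{-1/2}$. Condition on the digits of the other parity. Since $r^2=\frac12$, each of $Y$ and $Z$ is then uniform on an arithmetic progression with $\asymp r^{-n}$ terms and step $\asymp r^n$. Hence, uniformly in $\theta$,
\begin{equation}\label{anticonc}
\Pp(Y\in I)+\Pp(Z\in I)\lesssim r^n\quad\text{for every interval $I$ of length $r^n$.}
\end{equation}

Let $|\xi|=1$. If $|\tau|\geq\frac1{20}$, then $|\xi^{(n)}|\gtrsim1+r^{-n}|\zeta_1/\tau+Z|$. If $|\tau|<\frac1{20}$, then $|\xi^{(n)}|\gtrsim\varrho^{-n}$, because $|Z|<4$ and $\max\{|\zeta_1|,|\zeta_2|\}\geq\frac12$. By~\eqref{anticonc} and $s\geq m$, in both cases
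\[
|\xi^{(n)}|\gtrsim1\quad\text{and}\quad\EE\,|\xi^{(n)}|^{-s}\lesssim r^n .
\]
The second bound gives $\limsup_{\delta\to0}\Sigma_1\lesssim J^{-1/2}r^n$.

By~\eqref{anticonc} for $Y$, a given point lies within distance $r^n$ (in the coordinates $\theta,h$) of the limit image of $K_1$ for only a proportion $O(r^n)$ of the words. Together with the first bound, this gives $\limsup_{\delta\to0}\Sigma_2\lesssim J^{-1/2}r^n$. Therefore
\[
\limsup_{\delta\to0}\Sigma_1\Sigma_2\lesssim J^{-1}r^{2n}=r^{3n/m}.
\]
Choose $n$, and then $\delta$, so that $\Sigma_1\Sigma_2<\frac14$ for all the values of $s$. This inequality is an open condition on $a$, and Lemma~\ref{schur} applies.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm dim m}}
Shrink $\mathcal U$ so that (1) holds on it, and choose $a^\ast=(A^\ast,(\frac12,\frac12))\in\mathcal U$ generating a Zariski dense subgroup. Generic pairs do so. Indeed, for such a pair the first matrix generates a Zariski dense subgroup of a maximal torus of $\SL_m(\C)$, and in its eigenbasis neither the second matrix nor its inverse has a zero entry. The Lie algebra of the Zariski closure then contains all root spaces. A Zariski dense semigroup is strongly irreducible and proximal~\cite{GM}, so $a^\ast$ has a unique stationary measure $\eta$, see~\cite[Chapter~III]{BL}. It is supported in the invariant compact set $K_0$.

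Fix $x_0\in K_0$ and put $M_au:=u-\Qop_au+u(x_0)\chi$. For $s$ as in Proposition~\ref{LY} we have $H^{s-1/2}\subset C^0$, and
\begin{equation}\label{apriori}
\norm{u}_s\lesssim\norm{(I-\Qop_a^n)u}_s+\norm{u}_{s-1/2}\lesssim\norm{M_au}_s+\norm{u}_{s-1/2}.
\end{equation}
The same estimate holds with $I-t\Qop_a$, $0\leq t\leq1$, in place of $M_a$. These operators are therefore semi-Fredholm of constant index $0$. So is $M_a$, which differs from $I-\Qop_a$ by an operator of rank one.

The operator $M_{a^\ast}$ is injective on $C^0$. If $M_{a^\ast}u=0$, integration against $\eta$ gives $u(x_0)=0$. Then $u=\frac1l\sum_{j<l}\Qop_{a^\ast}^ju$, which tends to $\chi\int u\,d\eta$ by uniqueness of $\eta$. Evaluating at $x_0$ shows that $u=0$.

It follows that the $M_a$ are uniformly invertible on each $H^s$ for $a$ near $a^\ast$. Otherwise there would be $a_l\to a^\ast$ and $\norm{u_l}_s=1$ with $M_{a_l}u_l\to0$. A subsequence would converge in $H^{s-1/2}$ to an element of $\ker M_{a^\ast}=\{0\}$, contradicting~\eqref{apriori}.

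Let $\psi_a(\hat v)=\sum_jp_j\log(\norm{A_jv}/\norm v)$ and $u_a:=M_a^{-1}(\chi\psi_a)$. On $K_0$ we have $\psi_a=u_a(x_0)+u_a-\Qop_au_a$. Hence, for unit vectors with $\hat v\in K_0$,
\[
\sum_{|w|=l}p_w\log\norm{A_wv}=l\,u_a(x_0)+O(1).
\]
The average over $K_0$ of $\log(\norm{gv}/\norm g)$ is bounded uniformly in $g$. Thus $L_1(a)=u_a(x_0)$.

Work in a chart around $a^\ast$. By the chain rule, derivatives of $M_a$ of order $i$ in $a$ map $H^{s+i}$ boundedly into $H^s$. Apply finite differences $\partial_{t_1}\cdots\partial_{t_j}$, with steps $t_1,\dots,t_j$, to the equation $M_au_a=\chi\psi_a$. The discrete Leibniz rule and the uniform bound on $M_a^{-1}$ give, by induction on $j\leq k+1$,
\[
\norm{\partial_{t_1}\cdots\partial_{t_j}u_a}_{m+k+1-j}\lesssim|t_1|\cdots|t_j| .
\]
So $L_1$ is Lipschitz near $a^\ast$, with bounded distributional derivatives up to order $k+1$. It is therefore of class $C^k$. \qed

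\section{Coarse estimates near rotations}\label{coarse}

From here to the end of Section~\ref{densities} we prove Theorem~\ref{thm densities}. Assume that $R_1^4\neq I$. All constants depend only on $(R,p^0)$ and $q$.

Identify $\Pp(\R^2)$ with $\T=\R/2\pi\Z$, letting $x$ stand for the line through $v_x=(\cos\frac x2,\sin\frac x2)$. We write $|E|$ for length. Densities and $L^q$ norms refer to the normalized Lebesgue measure $\Leb$. On $z=e^{ix}$ the group $\SL_2(\R)$ acts by automorphisms of the unit disc, and $\ell(g):=2\log\norm g$ is the hyperbolic distance from $0$ to $g(0)$. The singular value decomposition gives points $u(g)$ and $y(g)=u(g^{-1})$ of $\T$ such that, with $\ell=\ell(g)$ and $u=u(g)$,
\begin{equation}\label{cartan}
\frac1{g'(x)}=e^{\ell}\sin^2\frac{x-u}2+e^{-\ell}\cos^2\frac{x-u}2,\qquad|gx-y(g)|\lesssim\frac{e^{-\ell}}{|x-u|}.
\end{equation}
In particular $e^{-\ell}\leq g'\leq e^\ell$ and $|g''|\leq e^{2\ell}$.

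After a conjugation that is close to the identity and continuous in $A$, the elliptic matrix $A_1$ is a rotation. Put
\[
\eps:=\max_i\ell(A_i).
\]
Then $\eps=0$ exactly when the tuple lies in a conjugate of $\SO(2)$. We assume $\eps>0$. By shrinking the neighborhood of $(R,p^0)$, we may take $\eps$ as small as we like.

We now let $\mu=\frac12\delta_I+\frac12\sum p_i\delta_{A_i}$, which does not change the stationary measures, and we write $\mu^n$ for its convolution powers. Let $S_n=g_1\cdots g_n$, where the $g_j$ are independent with law $\mu$, and let
\[
\tau_t:=\min\{n\colon\ell(S_n)\geq t\}.
\]
The setting is invariant under inverting all the $A_i$. So every statement proved for $\eta=\eta^+$ also holds for $\eta^-$.

\subsection{Separation of products}
We need two known results.

\begin{theorem}[Breuillard~{\cite[Corollary 1.6]{Br}}, see also~\cite{Br2}]\label{tits}
There is an absolute constant $c>0$ with the following property. If a finite set $F\subset\SL_2(\C)$ generates a group $\Gamma$ which is not virtually solvable, then every $f\in\ell^2(\Gamma)$ satisfies $\max_{g\in F}\norm{f(g^{-1}\cdot)-f}\geq c\norm f$.
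\end{theorem}

\begin{theorem}[Krick, Pardo and Sombra~{\cite[Theorem 1]{KPS}}]\label{nullst}
Let $f_1,\dots,f_s$ be integer polynomials in $b$ variables, with no common complex zero, of degree at most $d$ and with coefficients bounded by $e^h$. Then some non-zero integer equals $\sum P_jf_j$, where the $P_j$ are integer polynomials of degree $O_b(d^b)$ with coefficients bounded by $\exp(O_b(d^b(h+\log s+d)))$.
\end{theorem}

The next lemma is a uniform variant of~\cite[Corollary 1.10]{Br}, proved by the same method.

\begin{lemma}\label{separation}
The group generated by the $A_i$ is unbounded and preserves no finite subset of $\T$. There are constants $\beta>0$ and $D$ such that, for $n\geq\log(1/\eps)$, every set of matrices of diameter at most $\exp(-n^D)$ has $\mu^n$-measure at most $e^{-\beta n}$.
\end{lemma}

\begin{proof}
Choose $i$ with $\ell(A_i)=\eps$. Writing inverses as adjugates, define an integer polynomial in the entries of $X=(X_1,\dots,X_\kappa)$ by
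\[
P(X):=\tr X_1\cdot\Big(\tr\big([X_1,X_iX_1X_i^{-1}]^{120}\big)-2\Big),
\]
where $[\cdot,\cdot]$ is the group commutator. A virtually solvable subgroup of $\SL_2(\C)$ is triangularizable, or normalizes a maximal torus, or is finite of exponent dividing $120$. In the second case its elements outside the torus have trace $0$. So $P$ vanishes on every tuple taken from such a group.

If $e^{\pm\sqrt{-1}\vartheta}$ are the eigenvalues of $A_1$, a direct computation gives
\[
\tr[A_1,A_iA_1A_i^{-1}]=2+4\sin^4\vartheta\,\sinh^2\eps .
\]
Thus this commutator is hyperbolic and $|P(A)|\gtrsim\eps^2$. This proves the first statement, since a group preserving a finite subset of $\T$ is virtually solvable.

Let $X\in\SL_2(\C)^\kappa$ with $P(X)\neq0$. By Theorem~\ref{tits} and the parallelogram law, convolution by $\sum_jp_j\frac12(\delta_I+\delta_{X_j})$ has norm at most $e^{-\beta}$ on $\ell^2$, for a constant $\beta>0$. Its $n$-th power therefore has no atom of mass greater than $e^{-\beta n}$.

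Let $\Omega$ be a set of words of length $n$ in the letters $I,X_1,\dots,X_\kappa$, of probability greater than $e^{-\beta n}$. With a new variable $Y$, the polynomials
\[
\det X_j-1,\qquad1-YP(X),\qquad\text{the entries of }w(X)-w'(X)\quad(w,w'\in\Omega)
\]
have no common zero. Theorem~\ref{nullst} applies with $b=4\kappa+1$ and $d,h,\log s=O(n)$. Evaluating the resulting identity at $X=A$, $Y=1/P(A)$, we get
\[
1\leq\exp\big(Cn^{4\kappa+2}\log(1/\eps)\big)\max_{w,w'\in\Omega}\norm{w(A)-w'(A)}.
\]
The lemma follows with $D=4\kappa+4$.
\end{proof}

By the first statement, Furstenberg's theorem~\cite[Chapter~II]{BL} applies. Thus $L_1>0$, the stationary measure $\eta$ is unique, and there is a random point $\xi\in\T$ whose law given $g_1,\dots,g_n$ is $(S_n)_\ast\eta$. In particular, for every almost surely finite stopping time $\tau$,
\begin{equation}\label{stopping}
\eta=\EE\,(S_\tau)_\ast\eta .
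\end{equation}

\subsection{Equidistribution and exit times}
The following is a second order expansion of the kind used for weak disorder, see~\cite{PF}.

\begin{lemma}\label{weak disorder}
For every Lipschitz $f\colon\T\to\R$ and every $t\geq0$,
\[
\Big|\int f\,d\eta-\int f\,d\Leb\Big|\lesssim\eps^{1/3}\,\Lip(f),\qquad\EE\,\tau_t\lesssim(t+1)\,\eps^{-2}.
\]
\end{lemma}

\begin{proof}
Write a random element of law $\mu$ as $g(z)=e^{i\alpha}\frac{z-\omega}{1-\bar\omega z}$, with $|\omega|\lesssim\eps$. Put $r_j=\EE(1-\cos j\alpha)$. Since $R_1^4\neq I$, we have $r_1,r_2\geq4c_1$ for a constant $c_1>0$.

Move the point $z_0=\EE\omega/(1-\EE e^{-i\alpha})=O(\eps)$ to the origin by a conjugation of size $O(\eps)$. This affects neither the conclusions nor, after decreasing $c_1$, the bound on $r_1,r_2$. It replaces $\omega$ by $\omega+(e^{-i\alpha}-1)z_0+O(\eps^3)$. We may therefore assume
\[
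\EE\,\omega=O(\eps^3),\qquad\EE|\omega|^2\asymp\eps^2 .
\]
For the lower bound, use $A_1$ if $|z_0|\gtrsim\eps$, and a matrix with $\ell(A_i)=\eps$ otherwise.

Let $\gamma_j=\int z^jd\eta$. We claim that $|\gamma_j|\lesssim j\eps$ for $j\geq1$, and we may suppose that $j\eps$ is small. On the unit circle,
\[
g(z)^j=e^{ij\alpha}z^j\Big[1-j\omega\bar z+j\bar\omega z-j^2|\omega|^2+\tbinom j2\omega^2\bar z^2+\tbinom{j+1}2\bar\omega^2z^2+O(j^3\eps^3)\Big].
\]
By stationarity $r_j|\gamma_j|\lesssim j\eps$, which proves the claim when $r_j\geq c_1$. Suppose $r_j<c_1$. The function $j\mapsto\sqrt{r_j}$ is even and subadditive, so $j\geq3$ and $r_{j\pm1},r_{j\pm2}\geq c_1$. Hence $\gamma_{j\pm1},\gamma_{j\pm2}=O(j\eps)$. We also have
\[
\operatorname{Re}\big(1-\EE\,e^{ij\alpha}(1-j^2|\omega|^2)\big)\gtrsim r_j+j^2\eps^2,\qquad|\EE\,e^{\pm ij\alpha}\omega|\lesssim\eps\sqrt{r_j}+\eps^3 .
\]
Stationarity now gives $(r_j+j^2\eps^2)|\gamma_j|\lesssim j^2\eps^2\sqrt{r_j}+j^3\eps^3$, and the claim follows. Approximate $f$ within $O(\Lip(f)/d)$ by a trigonometric polynomial of degree $d$. The total error is $O(\Lip(f)(d^{-1}+d^2\eps))$, and we take $d\asymp\eps^{-1/3}$.

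For the second bound, let $F(z)=-\log(1-|z|^2)$ on the disc. Then
\[
\EE F(gz)-F(z)=\EE\log\frac{|1-\bar\omega z|^2}{1-|\omega|^2}=\EE|\omega|^2-\operatorname{Re}\big(z^2\,\EE\bar\omega^2\big)+O(\eps^3).
\]
Put $\tilde F(z)=F(z)+\operatorname{Re}(bz^2)$ with $b=\EE\bar\omega^2/(\EE e^{2i\alpha}-1)=O(\eps^2)$. Then $\EE\tilde F(gz)-\tilde F(z)\gtrsim\eps^2$, while $\tilde F(g(0))=\ell(g)+O(1)$. Apply this construction to the inverse matrices, and use optional stopping along the Markov chain $S_n^{-1}(0)$.
\end{proof}

In particular, for every arc $J$,
\begin{equation}\label{big arcs}
|J|\leq2\ \Rightarrow\ \eta(J)\leq\tfrac12,\qquad|J|\geq1\ \Rightarrow\ \eta(J)\geq\tfrac1{10}.
\end{equation}

\subsection{Test functions}
Fix a smooth even probability density $\varphi$ supported in $[-1,1]$, and put $\varphi_N(x)=e^N\varphi(e^Nx)$. Let $\rho_N^\pm$ be the density of $\eta^\pm\ast\varphi_N$.

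\begin{definition}
$\Test(s_1,s_2)$ is the set of functions $f\colon\T\to[-1,1]$ such that $\Lip(f)\leq e^{s_2}$ and $|\int_Jf\,dx|\leq e^{-s_1}$ for every arc $J$. We put
\[
\Theta(N):=\max_\pm\ \sup_{f\in\Test(N,N)}\Big|\int f\,d\eta^\pm\Big| .
\]
\end{definition}

This quantity plays the role of the \emph{detail} in~\cite{Ki}. If $|\psi|\leq1$, then a fixed multiple of $\psi\ast(\varphi_{N+1}-\varphi_N)$ lies in $\Test(N,N)$. Hence
\begin{equation}\label{increment}
\norm{\rho^\pm_{N+1}-\rho^\pm_N}_{L^1}\lesssim\Theta(N).
\end{equation}

\begin{lemma}\label{pullback}
Let $f\in\Test(N,N)$ and $s\geq1$, and let $g$ satisfy $j:=N-\ell(g)\geq0$. Then $f\circ g=Cf_1+f_2$, where $f_1\in\Test(j,j+2s)$, and $f_2$ is bounded by $1$ and supported in an arc of length $4e^{-s}$.
\end{lemma}

\begin{proof}
Let $\chi$ vanish within distance $e^{-s}$ of $u(g)$, equal $1$ beyond distance $2e^{-s}$, and be affine in between. Put $Cf_1=\chi\cdot f\circ g$. The Lipschitz bound follows from~\eqref{cartan}. The integral of $(f\circ g)\,g'$ over any arc is at most $e^{-N}$ in modulus. By~\eqref{cartan}, the supremum and the total variation of $\chi/g'$ are $O(e^{\ell(g)})$. Integration by parts gives the remaining bound.
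\end{proof}

\begin{proposition}\label{base}
Let $N_0=\lceil\frac16\log(1/\eps)\rceil$. Then $\norm{\rho^\pm_{N_0}-1}_{L^1}\lesssim\eps^{1/6}$, and $\Theta(N)\lesssim\eps^{1/18}$ for all $N\geq N_0$.
\end{proposition}

\begin{proof}
For the first bound, apply Lemma~\ref{weak disorder} to $\psi\ast\varphi_{N_0}$ with $|\psi|\leq1$. For the second, use~\eqref{stopping} with $\tau=\tau_{N-N_0}$, and Lemma~\ref{pullback} with $g=S_\tau$ and $e^{-s}=\eps^{1/18}$. Here $N_0-\eps\leq j\leq N_0$. Lemma~\ref{weak disorder} gives
\[
\Big|\int f_1\,d\eta\Big|\lesssim e^{-j}+\eps^{1/3}e^{j+2s},\qquad\int|f_2|\,d\eta\lesssim e^{-s}+\eps^{1/3}e^s ,
\]
and both are $O(\eps^{1/18})$.
\end{proof}

\section{A reverse H\"older inequality}\label{reverse}

Our induction hypothesis will be
\begin{equation}
\norm{\rho_N^+-1}_{L^1}\leq\delta_0\quad\text{and}\quad\norm{\rho_N^--1}_{L^1}\leq\delta_0,\tag{$H_N$}
\end{equation}
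where the constant $\delta_0$ is fixed in Proposition~\ref{Lq}. Stationarity reproduces this hypothesis inside every arc. We write $cI$ for the arc with the same center as $I$ and $c$ times its length.

\begin{lemma}\label{local}
Assume $(H_N)$. Let $I$ be an arc with $|I|\leq\frac13$, and let $E\subset I$ be a union of arcs of length at least $e^{-N}$. Then, with an absolute constant $C_0\geq1$,
\[
\eta(E)\leq C_0\,\eta(3I)\Big(\frac{|E|}{|I|}+\delta_0\Big).
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the first $n$ with $|S_n^{-1}(3I)|\geq1$. The martingale $\eta(S_n^{-1}(3I))$ converges to $\one_{3I}(\xi)$. By~\eqref{big arcs}, $\tau$ is therefore almost surely finite on the event $\xi\in3I$, and
\[
\eta(E)=\EE\big[\one_{\tau<\infty}\,\eta(S_\tau^{-1}E)\big],\qquad\Pp(\tau<\infty)\leq10\,\eta(3I).
\]

Put $g=S_\tau^{-1}$, so that $|g(3I)|\leq2$. We claim that $g'\lesssim1/|I|$ on $I$. If $u(g)\notin2I$, this holds because $g$ has bounded distortion on $I$, by~\eqref{cartan}. If $u(g)\in2I$, the complement of $3I$ is mapped within $O(e^{-\ell(g)}/|I|)$ of $y(g)$. Its image has length at least $2\pi-2$, so $g'\leq e^{\ell(g)}\lesssim1/|I|$.

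The set $E$ has at most $e^N|E|$ components. The $e^{-N}$-neighborhood $E'$ of $gE$ thus has length $O(|E|/|I|)$, and $\eta(gE)\leq\int_{E'}\rho_N^+\,d\Leb\leq|E'|+\delta_0$.
\end{proof}

The next argument is of the classical type in~\cite{CF}.

\begin{proposition}\label{Lq}
If $\delta_0=\delta_0(q)$ is small, then $(H_N)$ implies $\norm{\rho_N^\pm}_{L^{2q}}\lesssim1$. Moreover, for every partition $\mathcal J$ of $\T$ into equal arcs of length $r\geq e^{-N}$,
\begin{equation}\label{energy}
\sum_{J\in\mathcal J}\eta^\pm(J)^2\lesssim r .
\end{equation}
\end{proposition}

\begin{proof}
Let $M(x)$ be the supremum of $\eta(J)/|J|$ over open arcs $J\ni x$ of length at least $e^{-N}$. Both statements follow from $\norm M_{L^{2q}}\lesssim1$, which we now prove.

The set $\Omega_\lambda=\{M>\lambda\}$ is a union of such arcs. Every finite family of arcs has a subfamily of multiplicity at most two with the same union, so $\lambda|\Omega_\lambda|\leq2\eta(\Omega_\lambda)$. Let $\lambda\geq6$ and $B=12C_0$. Each component $I$ of $\Omega_\lambda$ has length at most $\frac13$. Its endpoints are not in $\Omega_\lambda$, so $\eta(3I)\leq3\lambda|I|$. Apply Lemma~\ref{local} to $E=I\cap\Omega_{B\lambda}$ and sum over $I$:
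\[
B\lambda\,|\Omega_{B\lambda}|\leq2\eta(\Omega_{B\lambda})\leq6C_0\lambda\big(|\Omega_{B\lambda}|+\delta_0|\Omega_\lambda|\big).
\]
Hence $|\Omega_{B\lambda}|\leq\delta_0|\Omega_\lambda|$, and it suffices to take $\delta_0=\frac12B^{-2q}$.
\end{proof}

\section{A smoothing inequality}\label{smooth}

In this section we assume $(H_N)$ and $N\geq\eps^{-1/20}$, so $N$ is large. A quantity is called \emph{negligible} if it is $O(\exp(-N^c))$ for a constant $c>0$. Multiplication by a fixed power of $N$ preserves this property. Put $K=N^{106}$ and $\gamma=\frac1{200}$.

\begin{lemma}\label{angles}
Let $1\leq t\leq N$ and $V=S_{\tau_t}$. There is a set $\Good$ of words, with $\Pp(V\notin\Good)\lesssim N^{-8}$, such that for every arc $J$ of length at least $e^{-t}$,
\[
\Pp\big(V\in\Good,\ y(V)\in J\big)+\Pp\big(V\in\Good,\ u(V)\in J\big)\lesssim K|J| .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{weak disorder}, $\EE\tau_t\lesssim N^{41}$. We discard the event $\tau_t>N^{49}$. Partition $\T$ into equal arcs $J$ of length between $e^{-t}$ and $2e^{-t}$.

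Suppose that $\ell(S_n)\geq t$ and $y(S_n)\in J$. By~\eqref{cartan}, $S_n$ maps all points at distance at least $1$ from $u(S_n)$ into $CJ$. By~\eqref{big arcs} these points have $\eta$-measure at least $\frac12$. Stationarity gives
\[
\Pp\big(\ell(S_n)\geq t,\ y(S_n)\in J\big)\leq2\eta^+(CJ).
\]
Considering $S_n^{-1}$, we get the same bound for $u(S_n)$ with $\eta^-$. Sum over $n\leq N^{49}$ and use~\eqref{energy}. For either angle, the probabilities $\pi_J$ that $\tau_t\leq N^{49}$ and that this angle of $V$ lies in $J$ satisfy $\sum_J\pi_J^2\lesssim N^{98}e^{-t}$. The arcs with $\pi_J>Ke^{-t}$ thus carry probability $O(N^{-8})$, and we discard the corresponding words as well.
\end{proof}

\begin{proposition}\label{smoothing}
Let $N^{1/(8D)}\leq t\leq N/2$ and $T=e^{\gamma t}$. Let $\nu$ be a probability on $\SL_2(\R)$ such that
\begin{enumerate}
\item $\norm{g-I}\leq Te^{-t}$ on the support of $\nu$;
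\item $(\nu\times\nu)\{(g,\tilde g)\colon\norm{g-\tilde g}\leq T^{-2}e^{-t}\}$ is negligible.
\end{enumerate}
Then, for every $f\in\Test((1+5\gamma)t,(1+7\gamma)t)$,
\[
\Big|\iint f(gx)\,d\nu(g)\,d\eta(x)\Big|\lesssim N^{-4}.
\]
\end{proposition}

\begin{proof}
Note that $1/T$ is negligible. The displacement $Z_g(y):=gy-y$, viewed as a small real number, is $O(Te^{-t})$, and so is its derivative in $y$. Put $\xi_1=T^4e^t$ and $\xi_2=T^8e^t$, and define
\[
\hat\nu_y(\xi):=\int e^{-i\xi Z_g(y)}d\nu(g),\qquad G(y,\xi):=|\hat\nu_y(\xi)|^2\,\one_{\xi_1\leq|\xi|\leq2\xi_2}.
\]
Let $V,W$ be independent copies of $S_{\tau_{11\gamma t}}$, and let $U=VW$. Then $e^{\ell(U)}\leq T^{23}$, and $\eta=\EE\,U_\ast\eta$ by~\eqref{stopping}. The purpose of $U$ is to randomize the frequency. We will prove that, for all $x_0\in\T$ and $\zeta\neq0$,
\begin{equation}\label{multiplier}
\EE\;G\big(Ux_0,\ \zeta/U'(x_0)\big)\lesssim N^{-8}.
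\end{equation}

\emph{Step 1: reduction to~\eqref{multiplier}.}
Partition $\T$ into equal arcs $J=[x_0,x_0+r)$ with $r\asymp e^{-2t/3}$. Let $\eta_J$ be the restriction of $\eta$ to $J$, translated to $[0,r)$. Fix $J$ and $U$, and write $y=Ux_0$ and $b=U'(x_0)\in[T^{-23},T^{23}]$. For $0\leq s<r$,
\[
gU(x_0+s)=y+bs+Z_g(y)+O\big(T^{46}r^2+T^{24}e^{-t}r\big).
\]
Since $\Lip(f)\leq T^7e^t$ and $54\gamma<\frac13$, the error changes $f$ by $O(1/T)$. Moreover $|Z_g(y)|\leq br$ and $e^{-t}\leq br\leq1$.

Let $F(s)=f(y+s)\chi(s/br)$, where $\chi$ is a fixed smooth cutoff, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Then $\norm F_{L^2(\R)}^2\lesssim br$ and $\Lip(F)\lesssim T^7e^t$. Integrating by parts, the integrals of $F$ over intervals are $O(T^{-5}e^{-t})$.

Take a Schwartz function $\psi$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$, and put $\psi_\xi(s)=\xi\psi(\xi s)$. Both $F-F\ast\psi_{\xi_2}$ and $F\ast\psi_{\xi_1}$ are uniformly $O(1/T)$. The rest of $F$ has Fourier support in $\{\xi_1\leq|\xi|\leq2\xi_2\}$ and squared $L^2$ norm $O(br)$. By Plancherel, Cauchy--Schwarz and the substitution $\zeta=b\xi$,
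\[
\Big|\int_J\int f(gUx)\,d\nu\,d\eta\Big|\lesssim\frac{\eta(J)}T+\Big(r\int_{|\zeta|\leq e^{2t}}|\hat\eta_J(\zeta)|^2\,G(y,\zeta/b)\,d\zeta\Big)^{1/2}.
\]
Take expectations, use~\eqref{multiplier}, and sum over the $2\pi/r$ arcs by Cauchy--Schwarz. The integral in the statement is then at most a constant times
\[
\frac1T+N^{-4}\Big(\sum_J\int_{|\zeta|\leq e^{2t}}|\hat\eta_J(\zeta)|^2d\zeta\Big)^{1/2}.
\]
Every finite positive measure $\varsigma$ on $\R$ satisfies
\begin{equation}\label{fejer}
\int_{|\zeta|\leq\xi}|\hat\varsigma(\zeta)|^2d\zeta\lesssim\xi\cdot(\varsigma\times\varsigma)\{|s-s'|\leq1/\xi\},
\end{equation}
as one sees by integrating a triangle function. Since $2t\leq N$, the last sum over $J$ is $O(1)$ by~\eqref{energy}. It remains to prove~\eqref{multiplier}.

\emph{Step 2: separating $V$ from $W$.}
Put $\delta=T^{-10}$. By Lemma~\ref{angles}, outside an event of probability $O(N^{-8})$ we have
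\[
V,W\in\Good,\qquad|x_0-u(W)|\geq N^{-114},\qquad|y(W)-u(V)|\geq N^{-114}.
\]
In that case~\eqref{cartan} gives $Wx_0=y(W)+O(N^{114}T^{-11})$. It then gives $Ux_0=y(V)+O(\delta)$ and $\log|\zeta/U'(x_0)|=\Xi(V,W)+O(\delta)$, where
\[
\Xi(V,W):=\log|\zeta|+\ell(V)-\log W'(x_0)+2\log\Big|\sin\frac{y(W)-u(V)}2\Big| .
\]
For $l\in\Z$ define
\begin{align*}
G_V(l)&:=|\hat\nu_{y(V)}(e^{l\delta})|^2\,\one_{\xi_1/2\leq e^{l\delta}\leq4\xi_2},\\
\pi_V(l)&:=\Pp\big(W\in\Good,\ l\delta\leq\Xi(V,W)<(l+1)\delta\ \big|\ V\big).
\end{align*}
For $|\xi|\lesssim\xi_2$, the function $|\hat\nu_y(\xi)|^2$ is even in $\xi$ and $O(T^9)$-Lipschitz in $(y,\log|\xi|)$. Hence, up to $O(N^{-8})$, the left side of~\eqref{multiplier} is at most $\EE\,\one_{V\in\Good}\sum_lG_V(l)\pi_V(l)$. Since $G_V\leq1$, the square of this quantity is at most
\begin{equation}\label{two factors}
\Big(\EE\,\one_{V\in\Good}\ \delta\sum_lG_V(l)\Big)\Big(\EE\,\one_{V\in\Good}\ \delta^{-1}\sum_l\pi_V(l)^2\Big).
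\end{equation}

\emph{Step 3: the first factor is negligible.}
The sum is a Riemann sum for $\int|\hat\nu_{y(V)}(\xi)|^2d\xi/\xi$ over $O(N)$ dyadic intervals. By~\eqref{fejer},
\[
\delta\sum_lG_V(l)\lesssim\frac NT+N\,(\nu\times\nu)\big\{|Z_g(y(V))-Z_{\tilde g}(y(V))|\leq1/\xi_1\big\}.
\]
By (2), we need only consider pairs with $\norm{g-\tilde g}>T^{-2}e^{-t}$. We have
\[
|Z_g(y)-Z_{\tilde g}(y)|\gtrsim|\det(v_y,g^{-1}\tilde g\,v_y)|.
\]
This determinant is a trigonometric polynomial of degree one in $y$. Its norm is comparable to that of the traceless part of $g^{-1}\tilde g$, hence to $\norm{g-\tilde g}$. So the set of $y$ with $|Z_g(y)-Z_{\tilde g}(y)|\leq T^{-4}e^{-t}$ lies in two arcs of length $O(1/T)$. By Lemma~\ref{angles}, the probability that $V\in\Good$ and $y(V)$ lies in these arcs is $O(K/T)$.

\emph{Step 4: the second factor is $O(K^2N)$.}
This is Kaufman's transversality argument~\cite{Ka}. With a further independent copy $\tilde W$,
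\[
\EE\,\one_{V\in\Good}\sum_l\pi_V(l)^2\leq\Pp\big(V,W,\tilde W\in\Good,\ |\Xi(V,W)-\Xi(V,\tilde W)|\leq\delta\big).
\]
Fix $W$ and $\tilde W$, and write $y=y(W)$ and $\tilde y=y(\tilde W)$. The difference $\Xi(V,W)-\Xi(V,\tilde W)$ depends on $V$ only through $u=u(V)$. On each of the two arcs between $y$ and $\tilde y$, its derivative in $u$ has modulus
\[
\frac{|\sin\frac{y-\tilde y}2|}{|\sin\frac{y-u}2\,\sin\frac{\tilde y-u}2|}\gtrsim|y-\tilde y| .
\]
Thus $u(V)$ is confined to two arcs of length $O(\min\{1,\delta/|y-\tilde y|\})$. Applying Lemma~\ref{angles} to $u(V)$ and then to $y(\tilde W)$, we bound the probability by $O(K^2\delta\log(1/\delta))$.

So the product~\eqref{two factors} is negligible, which proves~\eqref{multiplier}.
\end{proof}

\section{Densities of the stationary measures}\label{densities}

We now show that the random product meets, with high probability, a cluster to which Proposition~\ref{smoothing} applies.

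\begin{proposition}\label{step}
If $N\geq\eps^{-1/20}$ and $(H_N)$ holds, then $\Theta(N)\lesssim N^{-4}$.
\end{proposition}

\begin{proof}
Put $t_l=(1+\gamma)^l$. Partition $\Mat_2(\R)$ into dyadic cubes of side in $(\frac12e^{-t_l},e^{-t_l}]$, called cubes of level $l$. Let $Q_l(w)$ be the one containing $w$. Below, $n$ ranges over the powers of two in $[N^{1/(4D)},N^{1/(2D)}]$. There are $\gtrsim\log N$ of them, and all exceed $\log(1/\eps)$. Call $(n,l)$ \emph{admissible} if $\beta n/10\leq t_l\leq2n^D$.

\emph{Step 1: finding clusters.}
Fix $n$, and let $l_0$ and $l_1$ be its first and last admissible levels. Then $l_1-l_0=O(\log n)$. The support of $\mu^n$ meets at most $Ce^{4t_{l_0}+2\eps n}\leq e^{\beta n/2}$ cubes of level $l_0$. So $\mu^n(Q_{l_0}(w))\geq e^{-3\beta n/4}$ for $w$ outside a set of measure $e^{-\beta n/4}$. On the other hand $\mu^n(Q_{l_1}(w))\leq e^{-\beta n}$ by Lemma~\ref{separation}. For each non-exceptional $w$ there is thus an admissible $l$ with
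\begin{equation}\label{drop}
\mu^n(Q_{l+1}(w))\leq e^{-2\sqrt n}\,\mu^n(Q_l(w)).
\end{equation}

For each admissible $l$, take the points of the support of $\mu^n$ that satisfy~\eqref{drop}. Delete them from those cubes of level $l$ in which they have relative measure less than $e^{-\sqrt n}$. Call the remaining set $\W_{n,l}$, and let $\pi_{n,l}=\mu^n(\W_{n,l})$. Then
\begin{equation}\label{half}
\sum_l\pi_{n,l}\geq1-e^{-\beta n/4}-O(e^{-\sqrt n}\log n)\geq\tfrac12 .
\end{equation}

For each cube $Q$ of level $l$ that meets $\W_{n,l}$, fix $w_Q\in Q\cap\W_{n,l}$. Let $\nu_Q$ be the law of $w_Q^{-1}w$, where $w$ has law $\mu^n$ conditioned on $Q\cap\W_{n,l}$. This conditioned law gives mass at most $e^{-\sqrt n}$ to each cube of level $l+1$. Put $t=t_l$ and $T=e^{\gamma t}$. For small $\eps$ we have $\norm{w_Q^{\pm1}}\leq e^{\eps n}\leq T^{1/2}$, and $T^{-1}e^{-t}=e^{-t_{l+1}}$. Hence $t$ and $\nu_Q$ satisfy the hypotheses of Proposition~\ref{smoothing}.

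\emph{Step 2: one block length for each level.}
For each level $l$ that occurs in an admissible pair, choose an admissible $n=n_l$ that maximizes $\pi_{n,l}\,t_l/n$. Call the maximum $b_l$. Since the admissible $n$ are powers of two not exceeding $10t_l/\beta$,
\[
\sum_n\pi_{n,l}\leq b_l\sum_n\frac n{t_l}\leq\frac{20}\beta\,b_l .
\]
Summing over $l$ and using~\eqref{half}, we obtain
\begin{equation}\label{log gain}
\sum_lb_l\gtrsim\log N .
\end{equation}

\emph{Step 3: a stopping rule.}
Reveal the letters $g_1,g_2,\dots$ in order, keeping track of $j=N-\ell(S)$, where $S$ is the current product. This number starts at $N$, moves by at most $\eps$ at each letter, and tends to $-\infty$ almost surely.

Go through the levels in decreasing order. At level $l$, wait until $j\leq(1+6\gamma)t_l$. Then read
\[
\Big\lfloor\frac{\gamma t_l}{4\eps n_l}\Big\rfloor\geq\frac{\gamma t_l}{8\eps n_l}
\]
consecutive blocks of $n_l$ letters. If the product of some block lies in $\W_{n_l,l}$, declare success and stop at the end of that block. Otherwise pass to the next level, and stop after the last one.

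While the blocks of level $l$ are being read,
\begin{equation}\label{window}
|j-(1+6\gamma)t_l|\leq\gamma t_l/4+\eps\leq\gamma t_l/2 .
\end{equation}
This follows by induction over the levels. Indeed $N$ exceeds the first threshold, and $(1+6\gamma)(t_l-t_{l-1})\geq\gamma t_l$, so that $j$ is still above the next threshold when a level ends.

Each block starts at a stopping time and is independent of the past. By~\eqref{log gain}, the probability of never succeeding is at most
\[
\exp\Big(-\frac\gamma{8\eps}\sum_lb_l\Big)\leq N^{-c/\eps}\leq N^{-4}.
\]

\emph{Step 4: conclusion.}
Let $f\in\Test(N,N)$ and apply~\eqref{stopping} to this stopping time. Failure contributes at most $N^{-4}$ to $|\int f\,d\eta|$. In case of success, condition on the letters preceding the successful block and on the cube $Q$ that contains the block's product. Let $S$ be the product of the preceding letters, $l$ the level and $t=t_l$. The conditional contribution is
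\[
\iint(f\circ Sw_Q)(gx)\,d\nu_Q(g)\,d\eta(x).
\]
Since $w_Q$ is a possible value of the block, $j=N-\ell(Sw_Q)$ satisfies~\eqref{window}. Lemma~\ref{pullback} with $s=\gamma t/4$ gives $f\circ Sw_Q=Cf_1+f_2$, where $f_1\in\Test((1+5\gamma)t,(1+7\gamma)t)$. By Proposition~\ref{smoothing}, $f_1$ contributes $O(N^{-4})$. The contribution of $f_2$ is bounded by the largest $\eta$-measure of an arc of length $O(e^{-s})$. By~\eqref{energy} this is $O(e^{-s/2})$, which is negligible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm densities}]
Let $N\geq N_0$ and assume $(H_N)$. Then $\Theta(N)\lesssim N^{-10/9}$. For $N\leq\eps^{-1/20}$ this follows from Proposition~\ref{base}, and otherwise from Proposition~\ref{step}. If $(H_{N_0}),\dots,(H_N)$ hold, then~\eqref{increment} and Proposition~\ref{base} give
\[
\norm{\rho^\pm_{N+1}-1}_{L^1}\lesssim\eps^{1/6}+N_0^{-1/9},
\]
which implies $(H_{N+1})$ for small $\eps$. As $(H_{N_0})$ holds, $(H_N)$ holds for all $N\geq N_0$.

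Thus $\rho_N^\pm$ converges in $L^1$ to a density $\rho^\pm$ of $\eta^\pm$. With Proposition~\ref{Lq} we get, for $N\geq N_0$,
\[
\norm{\rho^\pm-\rho^\pm_N}_{L^1}\lesssim N^{-1/9},\qquad\norm{\rho^\pm-1}_{L^1}\lesssim N_0^{-1/9},\qquad\norm{\rho^\pm}_{L^{2q}}\lesssim1 .
\]
At parameters with $\eps=0$, the second bound gives continuity of $\rho^\pm$ in $L^1$. Where $\eps>0$, the measures $\eta^\pm$ vary weakly continuously, by uniqueness. So each $\rho_N^\pm$ varies continuously in $L^1$, and by the first bound so does $\rho^\pm$. Interpolation with the third bound gives continuity in $L^q$. Undoing the initial conjugation preserves these conclusions.
\end{proof}

\section{Differentiability of the Lyapunov exponent}\label{diff}

\begin{proof}[Proof of Theorem~\ref{thm dim 2}]
Item (1) holds because $A_1$ is elliptic, and (2) was noted after Lemma~\ref{separation}. For (3), take the neighborhood of Theorem~\ref{thm densities} with $q=2$. For $a=(A,p)$ in it, define
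\[
\Phi_a(v):=\int\log|\det(v,v_y)|\,d\eta_a^-(y),\qquad v\in\R^2\setminus\{0\}.
\]
Then $\Phi_a(sv_x)=\log|s|+\phi_a(x)$, where $\phi_a$ is the convolution of $\rho_a^-$ with $\log|\sin(\cdot/2)|$. The Fourier coefficients of this kernel are $O(1/|j|)$. Hence $a\mapsto\phi_a$ is continuous into the Sobolev space $H^1(\T)$.

Since $\det(A_iv,v_y)=\det(v,A_i^{-1}v_y)$, stationarity of $\eta_a^-$ shows that
\begin{equation}\label{harmonic}
\sum_ip_i\,\Phi_a(A_iv)-\Phi_a(v)\quad\text{does not depend on }v.
\end{equation}
Let $b=(B,p')$ be another parameter. Furstenberg's formula reads $L_1(b)=\sum_ip_i'\int\log\norm{B_iv_x}\,d\eta_b^+(x)$; for tuples in a compact group both sides vanish. By stationarity of $\eta^+_b$, it can be rewritten as
\begin{equation}\label{furstenberg}
L_1(b)=\int\Big(\sum_ip_i'\,\Phi_a(B_iv_x)-\Phi_a(v_x)\Big)\,d\eta_b^+(x).
\end{equation}
Taking $b=a$, we see that the constant in~\eqref{harmonic} is $L_1(a)$. Let $\Psi_a(b)\in L^2(\T)$ be the function $x\mapsto\sum_ip_i'\,\Phi_a(B_iv_x)$. Subtracting~\eqref{harmonic} from~\eqref{furstenberg} gives the exact formula
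\begin{equation}\label{exact}
L_1(b)-L_1(a)=\big\langle\Psi_a(b)-\Psi_a(a),\ \rho_b^+\big\rangle_{L^2}.
\end{equation}

We have $\Phi_a(gv_x)=\log\norm{gv_x}+\phi_a(gx)$, and the derivative of the last term in $g$ is $\phi_a'(gx)\,\partial_g(gx)$. The action of $\SL_2(\R)$ on $L^2(\T)$ by composition is strongly continuous. Therefore $b\mapsto\Psi_a(b)\in L^2$ is of class $C^1$, and $D\Psi_a(b)$ is jointly continuous in $(a,b)$. Since $\rho_b^+\to\rho_a^+$ in $L^2$ as $b\to a$, formula~\eqref{exact} shows that $L_1$ is differentiable at $a$, with
\[
DL_1(a)=\big\langle D\Psi_a(a),\ \rho_a^+\big\rangle_{L^2}.
\]
This expression is continuous in $a$.
\end{proof}

\section{Applications}\label{Schro}

Let $(\omega_n)_{n\in\Z}$ be i.i.d.\ real random variables taking finitely many values, and consider the operator
\[
(H_{\lambda,\omega}\psi)_n=-\psi_{n+1}-\psi_{n-1}+\lambda\,\omega_n\psi_n
\]
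on $\ell^2(\Z)$. Two values give the Anderson--Bernoulli model. The transfer matrices are
\[
\begin{bmatrix}\lambda\omega_n-E&-1\\1&0\end{bmatrix}.
\]
Let $L_1(E,\lambda)$ be their Lyapunov exponent and $\mathcal N(E,\lambda)$ the integrated density of states. In the Bernoulli case, Bourgain proved H\"older estimates in $E$ with exponent tending to $1$ as $\lambda\to0$, see~\cite{Bo2}, and $C^k$ regularity in $E$ for suitable small algebraic $\lambda$, see~\cite{Bo3}. The next statement covers all small couplings and includes differentiation in $\lambda$.

\begin{proposition}
The functions $L_1$ and $\mathcal N$ are of class $C^1$ in $(E,\lambda)$ on a neighborhood in $\R^2$ of the set $\{(E,0)\colon0<|E|<2\}$.
\end{proposition}

\begin{proof}
For $\lambda=0$ and $0<|E|<2$, the transfer matrices coincide and are conjugate to a rotation whose fourth power is not the identity. After a fixed conjugation, Theorems~\ref{thm dim 2} and~\ref{thm densities} apply near $(E,0)$. This proves the statement about $L_1$.

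Lift the projective maps to $\R$, continuously in the parameter $b=(B,p)$. By oscillation theory~\cite{DS}, $\mathcal N$ is a fixed affine function of the rotation number
\[
\operatorname{rot}(b)=\frac1{2\pi}\sum_ip_i\int(B_ix-x)\,d\eta_b^+(x).
\]
Let $F_a(x)=\frac1{2\pi}\int_0^x\rho_a^-(y)\,dy$. The function $F_a(x)-x/2\pi$ is periodic and depends continuously on $a$ in $H^1(\T)$. By stationarity of $\eta_a^-$, the function $\sum_ip_iF_a(A_ix)-F_a(x)$ is constant. By stationarity of $\eta_b^+$,
\[
\operatorname{rot}(b)=\int\Big(\sum_ip_iF_a(B_ix)-F_a(x)\Big)\,d\eta_b^+(x).
\]
These are the analogues of~\eqref{harmonic} and~\eqref{furstenberg}; compare the increment formula in~\cite{GK}. The argument of Section~\ref{diff}, with $F_a$ in place of $\Phi_a$, shows that $\operatorname{rot}$ is of class $C^1$.
\end{proof}

\end{document}
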